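\documentclass[twocolumn,twoside]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}

\newcommand{\bfu}{{\boldsymbol u}}
\newcommand{\bfv}{{\boldsymbol v}}
\newcommand{\bfw}{{\boldsymbol w}}
\newcommand{\bfx}{{\boldsymbol x}}
\newcommand{\bfy}{{\boldsymbol y}}
\newcommand{\bfz}{{\boldsymbol z}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cK}{{\cal K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\term}[1]{\textbf{\emph{#1}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{The Rate of Binary Deletion Codes\\ Near the Zero-Rate Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generalized sphere packing bound limits the size of a deletion-correcting code by the value of a linear program. When a fraction $p$ of the bits is deleted, this value grows exponentially for every $p<1/2$, while codes of positive rate are known only for $p<\sqrt2-1$. This paper studies the optimal rate $R(p)$ at that point. We prove that
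$$2^{-O(\delta^{-1}\log(1/\delta))}\leq R(\sqrt2-1-\delta)\leq 2^{-\Omega(\delta^{-1/2})}.$$
The rate therefore vanishes at $\sqrt2-1$, and it does so faster than any power of the gap. In particular, the exponentially small rates of the codes of Bukh, Guruswami, and H{\aa}stad cannot be avoided. This is unlike bit flips and unlike list decoding of deletions, where the rate is polynomial in the gap.

For the upper bound, we use a score function on words to produce many common subsequences, of average length $(2-\sqrt2)n$. We then show by a spectral argument that two suitably chosen words of a large code oscillate at common scales, and that this forces a longer common subsequence. The lower bound comes from a new outer code for the known construction.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Plotkin bound says that a binary code of positive rate cannot correct a fraction $1/4$ of bit flips. It is also known how the rate vanishes there: at the fraction $1/4-\delta$, the optimal rate lies between $\Omega(\delta^2)$ and $O(\delta^2\log(1/\delta))$~\cite{MRRW}. Let $A(n,r)$ be the largest size of a binary code of length $n$ that corrects $r$ deletions, and let
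$$R(p)=\limsup_{n\to\infty}\frac1n\log_2 A(n,\lfloor pn\rfloor).$$
The corresponding question for deletions goes back to Ullman~\cite{U67}: \term{where does $R(p)$ reach zero, and how fast?}

A natural tool is the packing of deletion balls. Kulkarni and Kiyavash~\cite{KK} bounded $A(n,r)$ by the fractional transversal number of the hypergraph of these balls. Fazeli, Vardy, and Yaakobi~\cite{FVY} developed this method for arbitrary channels and named it the \term{generalized sphere packing bound}; see~\cite{Y} for other asymptotic bounds. However, the linear program cannot answer our question. For every $p<1/2$, Guruswami and Wang~\cite{GW} gave codes of positive rate in which every word lies in a bounded number $L$ of the balls. The weight $1/L$ on each codeword is then a fractional matching, so the bound is exponentially large up to $p=1/2$.

The best known codes are due to Bukh, Guruswami, and H{\aa}stad~\cite{BGH}. Improving on random codes~\cite{KMTU}, they showed that $R(p)>0$ for all $p<p^*$, where
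$$p^*=\sqrt2-1.$$
With a random outer code, their construction has rate $2^{-O(\delta^{-2}\log(1/\delta))}$ at $p=p^*-\delta$. In the other direction, Bukh and Ma~\cite{BM} found common subsequences of length slightly above $n/2$ in sets of words. Guruswami, He, and Li~\cite{GHL} then proved that $R(p)=0$ for $p>1/2-10^{-40}$, which is the best published upper bound on the threshold.

Our goal is to describe $R(p)$ near $p^*$. The main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for all sufficiently small $\delta>0$,
$$2^{-C\delta^{-1}\log(1/\delta)}\leq R(p^*-\delta)\leq 2^{-c/\sqrt\delta}.$$
\end{theorem}

Thus $R(p^*-\delta)=2^{-\delta^{-\Theta(1)}}$. We do not determine the exponent of $\delta$ exactly. Since $R$ is nonincreasing, we also get the next corollary.

\begin{corollary}
$R(p)=0$ for all $p\geq p^*$. Hence the generalized sphere packing bound exceeds $A(n,\lfloor pn\rfloor)$ by an exponential factor for every $p\in[p^*,1/2)$.
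\end{corollary}

Let $\LCS(\bfx,\bfy)$ be the length of a longest common subsequence of $\bfx$ and $\bfy$. A code of length $n$ corrects $r$ deletions if and only if $\LCS(\bfx,\bfy)<n-r$ for all distinct codewords. Put
$$\gamma=1-p^*=2-\sqrt2.$$
We prove the upper bound in the following form.

\begin{theorem}\label{thm:lcs}
There is an absolute constant $c_1>0$ with the following property. If $W$ is a sufficiently large integer and $n\geq n_0(W)$, then every code $\cC\subseteq\{0,1\}^n$ with $|\cC|>2^{n/\sqrt W}$ contains distinct words $\bfx,\bfy$ with
$$\LCS(\bfx,\bfy)\geq\Big(\gamma+\frac{c_1}{\log^2W}\Big)n.$$
\end{theorem}

The proof has two parts. First, a score function on words defines a family of common subsequences whose average length can be computed. For the right choice of its parameter, this average is at least about $\gamma n$. Second, we bound from below the amount by which the longest common subsequence exceeds the average. A large code contains two words that agree statistically at all scales, and that agree position by position at scales above a power of $W$. Only $O(\log W)$ dyadic scales remain, so the two words cannot avoid oscillating at the same ones.

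Several ingredients have earlier sources. The selection of two codewords by their statistics follows~\cite{GHL} and uses a regularity argument for words in the manner of~\cite{APP,GHL}. The idea that a common scale of oscillation gives a logarithmically small gain appears in~\cite{BM,GHL}, where the gain is over $1/2$. Our score is the offline optimum of a two-state metrical task system~\cite{BLS}. Inequality~(\ref{eq:welch}) is a relative of the Welch bound~\cite{W74}. The use of separated scales in the construction is from~\cite{BM,BGH}.

The paper proceeds as follows. Section~\ref{sec:def} defines the score. Section~\ref{sec:gen} derives the common subsequences from it and counts their elements. Section~\ref{sec:upper} proves Theorem~\ref{thm:lcs} and the upper bound in Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:conc} lists open problems. The regularity argument is in the appendix.

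\section{Definitions and Preliminaries}\label{sec:def}

Words are binary unless stated otherwise, logarithms are to base $2$, and all constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $\bfx_{\leq i}$, $\bfx_{>j}$, and $\bfx_I$ for a prefix, a suffix, and the substring on an interval $I$. The \term{$m$-stretching} $\bfx^{(m)}$ repeats each symbol of $\bfx$ exactly $m$ times.

\begin{lemma}\label{lem:stretch}
Over any alphabet, $\LCS(\bfx^{(m)},\bfy^{(m)})\leq m\LCS(\bfx,\bfy)$.
\end{lemma}
\begin{IEEEproof}
In a common subsequence of the stretched words, keep the matched pairs numbered $1,m+1,2m+1,\ldots$. They come from distinct symbols of $\bfx$ and from distinct symbols of $\bfy$.
\end{IEEEproof}

A \term{predictor} for $\bfx$ is a word $\bfz$ of the same length, and a \term{switch} is an index $i$ with $z_i\neq z_{i+1}$. For $k\geq0$, the \term{score} of $\bfx$ is
$$S_k(\bfx)=\max_{\bfz}\big(|\{i:x_i=z_i\}|-k\,|\{i:z_i\neq z_{i+1}\}|\big).$$
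For an integer $k\geq1$, position $i$ is \term{$k$-marked} if $S_k(\bfx_{\leq i})>S_k(\bfx_{<i})$. We drop $k$ from the notation when it is fixed.

\begin{example}\label{ex:1}
Let $\bfx=1101110001000$ and $k=1$. The predictor $1111110000000$ has $11$ agreements and one switch, and it is optimal, so $S_1(\bfx)=10$. All positions except $3$, $7$, and $10$ are marked. For $k\geq4$ a constant predictor is optimal, and the score is $7$. \hfill$\Box$
\end{example}

\section{General Results and Observations}\label{sec:gen}

\subsection{Basic Properties of the Score}

\begin{lemma}\label{lem:basic}
Let $k\geq1$ be an integer.
\begin{enumerate}
\item Deleting a symbol lowers $S$ by $0$ or $1$.
\item $S(\bfx)+S(\bfy)-k\leq S(\bfx\bfy)\leq S(\bfx)+S(\bfy)$.
\item Each symbol occurs at most $S(\bfx)$ times in $\bfx$.
\item As a function of a real $\kappa\geq0$, the quantity $|\bfx|-S_\kappa(\bfx)$ is concave and nondecreasing. It is at most $\kappa$ times the number of runs of $\bfx$.
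\item If $|\bfx|=|\bfy|$ and the weights of $\bfx_I$ and $\bfy_I$ differ by at most $k$ for every interval $I$, then $\LCS(\bfx,\bfy)\geq S(\bfx)-k$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Removing a position from a predictor does not increase the number of switches and loses at most one agreement. A predictor extends to one more position by copying a neighbor. This proves 1). For 2), concatenate or split predictors, and for 3), use a constant predictor. The function in 4) is a minimum of nondecreasing affine functions, one of which comes from $\bfz=\bfx$.

For 5), take an optimal predictor for $\bfx$, with $r$ switches and hence $S(\bfx)+kr$ agreements. On each of its $r+1$ runs, match the predicted symbol in the two words. This loses at most $k$ agreements per run.
\end{IEEEproof}

For the rest of this section, fix positive integers $k$ and $W$ and two $W$-stretched words $\bfu,\bfv$ of length $N$. Let $p_s$ and $q_s$ be the $s$-th marked positions of $\bfu$ and $\bfv$. We use $s$ as a coordinate. For $I=(s,s']$, let $\bfu[I]=\bfu_{(p_s,p_{s'}]}$, and define $\bfv[I]$ in the same way. By Lemma~\ref{lem:basic},
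\begin{equation}\label{eq:len}
|I|\leq S(\bfu[I])\leq|I|+k,
\end{equation}
so $\bfu[I]$ contains each symbol at most $|I|+k$ times. Also, any $4k$ consecutive positions contain at least $k$ marks.

Define
\begin{align*}
X(s)&=1-\tfrac1k\,(\text{number of ones in }\bfu[(s,s+k]]),\\
Y(s)&=1-\tfrac1k\,(\text{number of zeros in }\bfu[(s,s+k]]),
\end{align*}
and define $X',Y'$ from $\bfv$ in the same way. These numbers lie in $[-1,1]$. Summing over an interval gives
\begin{equation}\label{eq:X}
\sum_{s\in I}X(s)=|I|-(\text{number of ones in }\bfu[I])+O(k),
\end{equation}
and likewise for $Y$, $X'$, and $Y'$. A subscript $D$ denotes an average:
\begin{align*}
X_D(s)&=\frac1D\sum_{a=1}^DX(s+a),\\
F_D(s,t)&=\frac1{D^2}\sum_{a,b=1}^DF(s+a,t+b).
\end{align*}

\subsection{Good Pairs and Slack}

For $0\leq i,j\leq N$, let
$$\lambda(i,j)=S(\bfv)-S(\bfu_{\leq i}\bfv_{>j}).$$
This function is nonincreasing in $i$ and nondecreasing in $j$. By Lemma~\ref{lem:basic},
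\begin{equation}\label{eq:level}
\big|\lambda(i,j)-\big(S(\bfv_{\leq j})-S(\bfu_{\leq i})\big)\big|\leq k.
\end{equation}
A pair $(i,j)$ is \term{good} if $u_i=v_j$ and
$$S(\bfu_{<i}\,u_i\,\bfv_{>j})>S(\bfu_{<i}\bfv_{>j}).$$
Its \term{level} is $\lambda(i,j)$. For a good pair,
\begin{equation}\label{eq:good}
\lambda(i-1,j-1)=\lambda(i,j)=\lambda(i-1,j)-1.
\end{equation}
Let $G(s,t)$ be the number of good pairs of level $t-s$ with $p_{s-1}<i\leq p_s$.

The good pairs of one level form a common subsequence. We now measure how far it is from a longest one. Fix an interval $\Omega=(a_0,b_0]$ of positions, which we call a \term{window}, and let
$$H(i,j)=\LCS(\bfu_{(a_0,i]},\bfv_{(a_0,j]}).$$
Let $\Sigma$ be the interval of all $s$ for which $p_{s\pm3k}$ and $q_{s\pm3k}$ lie in $\Omega$. All coordinates below are in $\Sigma$. Put $j_f(i)=\max\{j:\lambda(i,j)\leq f\}$ and
\begin{align*}
h(s,t)&=H\big(p_s,j_{t-s}(p_s)\big),\\
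M(s,t)&=h(s,t)-h(s-1,t-1)-G(s,t).
\end{align*}
We call $M$ the \term{slack}.

\begin{lemma}\label{lem:slack}
We have $M\geq0$ and
\begin{equation}\label{eq:lip}
h(s,t)-h(s',t')=O(|s-s'|+|t-t'|+k).
\end{equation}
For $D\geq k$, the sum $\sum_{a=1}^L(G_D+M_D)(s+a,t+a)$ is at most $\LCS(\bfu_\Omega,\bfv_\Omega)$ and at least
$$\LCS\big(\bfu[(s,s+L]],\bfv[(t,t+L]]\big)-O(D).$$
\end{lemma}
\begin{IEEEproof}
The function $j_f(i)$ is nondecreasing in $i$, and hence so is $H(i,j_f(i))$. If $(i,j)$ is a good pair of level $f$, then (\ref{eq:good}) gives $j-1=j_f(i-1)$ and $j\leq j_f(i)$. So $j$ is determined by $i$ and $f$, and
$$H(i,j_f(i))\geq H(i,j)=H(i-1,j_f(i-1))+1.$$
Summing over $p_{s-1}<i\leq p_s$ proves $M\geq0$.

By (\ref{eq:level}), $q_{t-k}\leq j_{t-s}(p_s)<q_{t+k+1}$. Therefore $h(s,t)=H(p_s,q_t)+O(k)$, which together with (\ref{eq:len}) gives (\ref{eq:lip}). Finally, the sum telescopes to $h_D(s+L,t+L)-h_D(s,t)$. This is at most $\LCS(\bfu_\Omega,\bfv_\Omega)$, and it equals $H(p_{s+L},q_{t+L})-H(p_s,q_t)+O(D)$. The lower bound follows because common subsequences can be concatenated.
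\end{IEEEproof}

\subsection{Counting Good Pairs}

Although goodness depends on both words, the number of good pairs in a square is nearly a bilinear expression.

\begin{lemma}\label{lem:count}
For $D\geq k$,
\begin{align*}
G_D(s,t)=1&-X_D(s)Y'_D(t)-Y_D(s)X'_D(t)\\
&+O(k/D+1/W).
\end{align*}
\end{lemma}
\begin{IEEEproof}
Let $I=(s,s+D]$ and $J=(t,t+D]$. By (\ref{eq:level}), $D^2G_D(s,t)$ differs by $O(kD)$ from the number of good pairs in $\bfu[I]\times\bfv[J]$. We count the latter.

For $b\in\{0,1\}$, let $P_b(i)$ be the best score of a predictor for $\bfu_{\leq i}$ that is followed by the symbol $b$, where a switch to $b$ is also charged. Thus $P_b(0)=0$ and
$$P_b(i)=\max_{b'}\big(P_{b'}(i-1)+[u_i=b']-k[b\neq b']\big).$$
Put $\rho_i=P_1(i)-P_0(i)$ and $\xi_i=2u_i-1$. Then $\rho_i$ is obtained by truncating $\rho_{i-1}+\xi_i$ to $[-k,k]$, and position $i$ is unmarked exactly when $\xi_i\rho_{i-1}<0$. In the same way, let $Q_b(j)$ be the best score of a predictor for $\bfv_{>j}$ that is preceded by $b$, and put $\sigma_j=Q_1(j)-Q_0(j)$. Then $\sigma_{j-1}$ is the truncation of $\sigma_j+2v_j-1$. We have
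\begin{align*}
S(\bfu_{<i}\bfv_{>j})&=\max_b\big(P_b(i-1)+Q_b(j)\big),\\
S(\bfu_{<i}u_i\bfv_{>j})&=\max_b\big(P_b(i-1)+[u_i=b]+Q_b(j)\big).
\end{align*}
So a pair with $u_i=v_j$ fails to be good exactly when $\xi_i(\rho_{i-1}+\sigma_j)<0$. Call such a pair bad.

View $\rho$ and $\sigma$ as walks on $[-k,k]$, and name each of the $2k$ edges by its midpoint. If $u_i=v_j=1$ and $\rho_{i-1}+\sigma_j<0$, then neither walk is at $k$, so both move up. It follows that the bad pairs are exactly the pairs of up-steps across edges $e,e'$ with $e+e'\leq0$, and the pairs of down-steps across edges $e,e'$ with $e+e'\geq0$.

Let $a_e$ count the steps of $\rho$ within $\bfu[I]$ that cross $e$ toward zero, and define $b_e$ for $\sigma$ within $\bfv[J]$. Crossings of an edge alternate in direction, so each direction occurs $a_e+O(1)$ times for $\rho$ and $b_e+O(1)$ times for $\sigma$. Let $U_b$ and $V_b$ count the symbol $b$ in $\bfu[I]$ and $\bfv[J]$. The steps of $\rho$ toward zero are the unmarked positions, so
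$$\sum_ea_e=U_0+U_1-D.$$
The same argument for suffix scores, with part 2) of Lemma~\ref{lem:basic}, gives
$$\sum_eb_e=V_0+V_1-D+O(k).$$
Both sums are $O(D)$. Hence the number of bad pairs is
$$\sum_ea_e\sum_{e'}b_{e'}+\sum_ea_eb_{-e}+O(kD).$$
A run crosses each edge at most once, so $a_e=O(D/W+1)$. The middle term is therefore $O(D^2/W+D)$.

Up to $O(kD+D^2/W)$, the number of good pairs is thus
\begin{align*}
&U_0V_0+U_1V_1-(U_0+U_1-D)(V_0+V_1-D)\\
&\quad=D^2-(D-U_1)(D-V_0)-(D-U_0)(D-V_1).
\end{align*}
Now apply (\ref{eq:X}).
\end{IEEEproof}

\begin{example}\label{ex:2}
Suppose that both words are balanced and have marks of density $g$. Then $X$ and $Y$ have mean $1-1/(2g)$, and there are $gN$ values of $s$. If distant parts of the words are uncorrelated, Lemma~\ref{lem:count} suggests that an average level has
$$g\Big(1-2\big(1-\tfrac1{2g}\big)^2\Big)N=\Big(2-g-\frac1{2g}\Big)N$$
good pairs. This is largest at $g=1/\sqrt2$, where it equals $\gamma N$. The next section makes this rigorous and then bounds the slack from below. \hfill$\Box$
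\end{example}

\section{The Upper Bound}\label{sec:upper}

\subsection{Regular Windows}

Fix a large integer $W$, and put $K=W^2$ and $\eta=W^{-1/4}$. Let $\cK$ be the set of integers obtained from $1$ by iterating
$$k\mapsto\min\{K,\lceil(1+\eta)k\rceil\}.$$
Then $|\cK|=O(W^{1/4}\log W)$. The \term{profile} of a word $\bfu$ lists, for every multiple $i$ of $K$, the weight of $\bfu_{\leq i}$ and the scores $S_k(\bfu_{\leq i})$ for $k\in\cK$. The \term{$Q$-view} of $\bfu$ at position $i$ consists of $u_i,\ldots,u_{i+Q-1}$ together with their $k$-marks for all $k\in\cK$.

A window $\Omega$ is \term{$Q$-regular} for $(\bfu,\bfv)$ if the following hold.
\begin{itemize}
\item It ends at least $K+Q$ positions before the end of the words.
\item It splits into $Q$ intervals of equal length, which is at least $Q$.
\item On each of these intervals, the law of the $Q$-view of $\bfu$ at a uniformly random position is within total variation distance $1/Q$ of the law of the $Q$-view of $\bfu$ on $\Omega$. The law of the $Q$-view of $\bfv$ on each interval is also within $1/Q$ of that law.
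\end{itemize}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:select}
Let $W$ be sufficiently large, $Q\geq2$, and $n\geq n_0(W,Q)$. Every code $\cC\subseteq\{0,1\}^n$ with $|\cC|>2^{n/\sqrt W}$ contains two distinct words whose $W$-stretchings $\bfu,\bfv$ have the same profile and have disjoint $Q$-regular windows that cover at least $(1-2/Q)Wn$ positions.
\end{lemma}

It therefore suffices to treat one window.

\begin{theorem}\label{thm:window}
There is an absolute constant $c_1>0$ such that the following holds for all sufficiently large $W$ and all $Q\geq Q_0(W)$. If $\bfu,\bfv$ are $W$-stretched words of equal length with the same profile, and $\Omega$ is $Q$-regular for them, then
$$\LCS(\bfu_\Omega,\bfv_\Omega)\geq\Big(\gamma+\frac{2c_1}{\log^2W}\Big)|\Omega|.$$
\end{theorem}

To prove this, fix $W$ and take any sequence of such triples $(\bfu,\bfv,\Omega)$ with $Q\to\infty$. Passing to a subsequence, we may assume that the law of the views of every fixed length converges and that
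$$\ell=\lim\frac{\LCS(\bfu_\Omega,\bfv_\Omega)}{|\Omega|}$$
exists. It is enough to show that $\ell\geq\gamma+\Omega(1/\log^2W)$. We pass to further subsequences when needed.

\subsection{The Limiting Field}

We first choose $k$. Let $g_k$ be the limiting density of $k$-marks of $\bfu$ in $\Omega$. By Lemma~\ref{lem:basic}, $g_k=\lim S_k(\bfu_\Omega)/|\Omega|\geq1/2$.

Since the profiles agree, the weights of $\bfu$ and $\bfv$ on any subinterval of $\Omega$ differ by at most $K$. Part 5) of Lemma~\ref{lem:basic} then gives $\ell\geq g_K$. We may therefore assume that $g_K\leq1/\sqrt2$.

By part 4) of the same lemma, $1-g_k\leq k/W$, and consecutive elements $k<k'$ of $\cK$ satisfy
$$1-g_{k'}\leq(1+\eta)(1-g_k)+1/W.$$
From now on, let $k$ be the first element of $\cK$ with $g_k\leq1/\sqrt2$, and write $g=g_k$. Then
\begin{equation}\label{eq:g}
1/\sqrt2-\eta\leq g\leq1/\sqrt2,\qquad 4\leq k\leq K.
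\end{equation}
We use the notation of Section~\ref{sec:gen} for this $k$. Equality of the profiles gives $|\Sigma|/|\Omega|\to g$.

Let $Z=\lfloor|\Sigma|/\sqrt Q\rfloor$. Choose $s_0$ uniformly among the points of $\Sigma$ at distance at least $2Z$ from its ends. Independently choose $f$ uniformly in $[-Z,Z]$, and put $t_0=s_0+f$. Consider the sequences $X,Y$ shifted by $s_0$, the sequences $X',Y'$ shifted by $t_0$, and the arrays $G$, $M$, and
$$d(s,t)=h(s,t)-h(s,t-1)$$
shifted by $(s_0,t_0)$. Their values lie in a finite set that depends only on $W$. Along a subsequence, their joint law therefore converges. A bounded shift of $(s_0,t_0)$ changes its law by $o(1)$, so the limit is a stationary random field on $\mathbb Z^2$. We keep the same letters for it and write $\E$ for its expectation. Every relation of Section~\ref{sec:gen} that involves finitely many of these values remains valid in the limit.

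Given $s_0$, the position $q_{t_0}$ is uniform among the marks of an interval of positions. This interval consists of $\Omega(\sqrt Q)$ whole parts of the window and at most two partial ones. By regularity, the marked words that follow $p_{s_0}$ and $q_{t_0}$ are therefore independent and identically distributed in the limit. In particular, $(X',Y')$ is an independent copy of $(X,Y)$.

\begin{lemma}\label{lem:base}
$\ell\geq\gamma+g\,\E M-O(\eta)$.
\end{lemma}
\begin{IEEEproof}
For each $f$, the sum of $(G+M)(s,s+f)$ over the range of $s_0$ telescopes to at most $\LCS(\bfu_\Omega,\bfv_\Omega)$. Hence $\ell\geq g(\E G+\E M)$. Take expectations in Lemma~\ref{lem:count} and let $D\to\infty$. By independence,
$$\E G=1-2\,\E X\,\E Y+O(1/W).$$
By (\ref{eq:X}), $\E X+\E Y=2-1/g$, and so $\E X\,\E Y\leq(1-\frac1{2g})^2$. Thus
$$g\,\E G\geq2-g-\frac1{2g}-O(1/W),$$
and the lemma follows from (\ref{eq:g}).
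\end{IEEEproof}

\subsection{Coarse and Fine Scales}

The remaining argument is organized by the correlation
$$\Gamma(D)=\E\big[X_D(0)Y_D(0)\big].$$
We show that $\ell$ exceeds $\gamma$ if $\Gamma$ is small at a coarse scale, if it is large at a fine scale, or if it changes in between.

\begin{lemma}\label{lem:coarse}
$\ell\geq g\big(1-2\Gamma(W^3)\big)-O(1/W)$.
\end{lemma}
\begin{IEEEproof}
Since the profiles agree, $p_s$ and $q_s$ lie in the same block of $K$ positions. The weights of $\bfu_{\leq p_s}$ and $\bfv_{\leq q_s}$ therefore differ by at most $K$, and so do their numbers of zeros. For $D=W^3$, equation (\ref{eq:X}) gives $X'_D(s)=X_D(s)+O(1/W)$, and likewise for $Y$. By Lemma~\ref{lem:count},
$$G_D(s,s)=1-2X_D(s)Y_D(s)+O(1/W).$$
Sum this over $s$ and apply Lemma~\ref{lem:slack}.
\end{IEEEproof}

\begin{lemma}\label{lem:fine}
For every sufficiently large integer $A$ there is $c_A>0$ such that, for all sufficiently large $W$, the inequality $\Gamma(Ak)\geq0.06$ implies $\E M\geq c_A$.
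\end{lemma}
\begin{IEEEproof}
Put $D=Ak$, $L=AD$, and $b=\lfloor k/4\rfloor$. Consider the marked word that follows $p_{s_0}$. For $i=b,2b,\ldots,\lceil8L/b\rceil b$, count the ones and the marks among its first $i$ positions, divide both counts by $b$, and round down. Call the resulting list the pattern of $s_0$, and define the pattern of $t_0$ from $\bfv$. Consecutive entries of each kind differ by $0$ or $1$, so there are at most $\Pi=2^{O(A^2)}$ patterns.

Suppose that the two patterns agree. For every $i\leq8L$, the two counts of ones then differ by at most $k/2$, and so do the two counts of marks. Hence the $r$-th marks of the two words are at most $4k$ positions apart for all $r\leq L+D+k$. Part 5) of Lemma~\ref{lem:basic} and (\ref{eq:len}) give
$$\LCS\big(\bfu[(s_0,s_0+L]],\bfv[(t_0,t_0+L]]\big)\geq L-5k.$$
Moreover, by (\ref{eq:X}), $X'_D(t_0+a)=X_D(s_0+a)+O(1/A)$ for $a\leq L$, and likewise for $Y$. Put
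$$\Theta=\frac1L\sum_{a=1}^LX_D(s_0+a)Y_D(s_0+a).$$
Lemmas~\ref{lem:slack} and~\ref{lem:count} now yield
\begin{equation}\label{eq:fine}
\frac1L\sum_{a=1}^LM_D(s_0+a,t_0+a)\geq2\Theta-O(1/A+1/W).
\end{equation}
If $\Theta\geq0.03$, the right side is at least $0.05$.

In the limit, $\E\Theta\geq0.06$ and $\Theta\leq1$, so the event $\Theta\geq0.03$ has probability at least $0.03$. Let $\pi_r$ be the probability that this event occurs and $s_0$ has the $r$-th pattern. The two marked words are independent and identically distributed. So, with probability at least
$$\sum_r\pi_r^2\geq0.03^2/\Pi,$$
the event occurs and the patterns agree. The left side of (\ref{eq:fine}) is nonnegative and has expectation $\E M$. Hence $\E M\geq0.05\cdot0.03^2/\Pi$.
\end{IEEEproof}

\subsection{Intermediate Scales}

The next lemma is the source of the factor $1/\log^2W$. Two words that oscillate at nearly the same frequency make $G$ vary slowly along the diagonals and quickly across them. The function $h$ has bounded slope and can absorb only part of this variation. The rest must appear in the slack.

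\begin{lemma}\label{lem:middle}
If $A\leq W$ is a power of $4$, then
$$|\Gamma(Ak)-\Gamma(W^3)|=O\Big((\E M)^{1/4}\sqrt{\log W}+A^{-1/4}+\frac{\log W}{\sqrt W}\Big).$$
\end{lemma}
\begin{IEEEproof}
Let $\nu$ be the real part of the cross-spectral measure of $X$ and $Y$ on $(-\pi,\pi]$. It is an even signed measure of total variation at most $1$, and
$$\Gamma(D)=\int\Phi_D\,d\nu,\qquad\Phi_D(\omega)=\Big(\frac{\sin(D\omega/2)}{D\sin(\omega/2)}\Big)^2.$$
For a component $F$ of the field and a set $E$ of frequency pairs, let $\|F\|_E$ be the $L^2$ norm of the spectral projection of $F$ to $E$. The multiplier of the average $F\mapsto F_D$ has modulus at least $1/2$ on $[-1/D,1/D]^2$. Hence
\begin{equation}\label{eq:low}
\|F\|_E^2\leq4\,\E F_D^2\quad\text{for }E\subseteq[-1/D,1/D]^2.
\end{equation}

For $j\geq0$, let $B_j=(2^{-j-1}/k,\,2^{-j}/k]$, and put
$$\alpha_j=\|d\|^2_{B_j\times(-B_j)},\qquad\mu_j=\|M\|^2_{B_j\times(-B_j)}.$$
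By (\ref{eq:lip}) and telescoping, $d_k=O(1)$ and $0\leq M_k\leq(G+M)_k=O(1)$. Therefore $\E M=O(1)$, and (\ref{eq:low}) gives
\begin{equation}\label{eq:budget}
\sum_j\alpha_j=O(1),\qquad\sum_j\mu_j=O(\E M).
\end{equation}

Let $B\subseteq B_j$ be an interval. Split it into $T$ intervals $I_1,\ldots,I_T$ of equal length, and let $E=\bigcup_rI_r\times(-I_r)$. We estimate $\|w\|_E$ in two ways, where
$$w(s,t)=X(s)Y'(t)+Y(s)X'(t).$$

For the lower bound, let $X_I$ and $Y_I$ be the spectral projections to an interval $I$, evaluated at $0$. Put $\kappa=\E[X_I\overline{Y_I}]$, so that $\operatorname{Re}\kappa=\nu(I)$. Since $(X',Y')$ is an independent copy of $(X,Y)$,
\begin{align}
\|w\|^2_{I\times(-I)}&=\E\big|X_I\overline{Y'_I}+Y_I\overline{X'_I}\big|^2\nonumber\\
&=2\,\E|X_I|^2\,\E|Y_I|^2+2\operatorname{Re}(\kappa^2)\nonumber\\
&\geq2|\kappa|^2+2\operatorname{Re}(\kappa^2)=4\nu(I)^2.\label{eq:welch}
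\end{align}
Summing over $I_1,\ldots,I_T$ gives $\|w\|_E^2\geq4\nu(B)^2/T$.

For the upper bound, write
$$w=1-(G+M)+M+e,\qquad e=G-1+w.$$
The constant term has no spectrum in $E$. Lemma~\ref{lem:count} and (\ref{eq:low}), with $D=2^jk$, give $\|e\|_E=O(2^{-j}+1/W)$. By the definitions of $M$ and $d$,
$$(G+M)(s,t)-(G+M)(s,t-1)=d(s,t)-d(s-1,t-1).$$
Every $(\omega,\omega')\in E$ satisfies $|\omega+\omega'|\leq|\omega'|/T$. So $|1-e^{-i(\omega+\omega')}|\leq\frac2T|1-e^{-i\omega'}|$ on $E$, and $\|G+M\|_E\leq2\sqrt{\alpha_j}/T$.

Put $\varepsilon_j=\sqrt{\mu_j}+2^{-j}+1/W$. The two estimates give
$$|\nu(B)|=O\big(\sqrt{\alpha_j/T}+\varepsilon_j\sqrt T\big).$$
Choosing $T=\max\{1,\lceil\sqrt{\alpha_j}/\varepsilon_j\rceil\}$, we obtain
$$|\nu(B)|=O\big((\alpha_j\mu_j)^{1/4}+\sqrt{\mu_j}+2^{-j/2}+W^{-1/2}\big).$$
Let $A=4^{j_0}$ and $J=\lceil4\log W\rceil$. Sum the last bound over $j_0\leq j<J$, using H\"older's inequality and (\ref{eq:budget}). It follows that every subinterval of $(2^{-J}/k,\,2^{-j_0}/k]$ has $\nu$-measure at most $\Delta$ in absolute value, where
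$$\Delta=O\big(\sqrt J\,(\E M)^{1/4}+A^{-1/4}+J/\sqrt W\big).$$

It remains to integrate $\Phi_{Ak}-\Phi_{W^3}$ against $\nu$. Recall that $\Phi_D(\omega)\leq\pi^2/(D\omega)^2$, that $1-\Phi_D(\omega)=O(D^2\omega^2)$, and that $\Phi_D$ has total variation $O(1)$. The frequencies with $|\omega|>2^{-j_0}/k$ thus contribute $O(1/A)$, and those with $|\omega|\leq2^{-J}/k$ contribute $O(W^{-2})$. By integration by parts, the remaining frequencies contribute $O(\Delta)$.
\end{IEEEproof}

\subsection{Completing the Proof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:window}]
Fix a power $A$ of $4$, so large that Lemma~\ref{lem:fine} applies and the term $O(A^{-1/4})$ in Lemma~\ref{lem:middle} is below $0.003$. This is an absolute constant. Let $W$ be large.

If $\Gamma(W^3)\leq0.07$, then Lemma~\ref{lem:coarse} and (\ref{eq:g}) give $\ell\geq0.6>\gamma+0.01$. If $\Gamma(Ak)\geq0.06$, then $\E M\geq c_A$ by Lemma~\ref{lem:fine}. Otherwise $\Gamma(W^3)-\Gamma(Ak)>0.01$, and Lemma~\ref{lem:middle} gives $\E M=\Omega(1/\log^2W)$. In the last two cases, Lemma~\ref{lem:base} yields $\ell\geq\gamma+\Omega(1/\log^2W)$, because $\eta=W^{-1/4}$.
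\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:lcs}]
Apply Lemma~\ref{lem:select} with $Q\geq\max\{W,Q_0(W)\}$, and concatenate the common subsequences that Theorem~\ref{thm:window} gives in the regular windows. For large $W$,
\begin{align*}
\LCS(\bfu,\bfv)&\geq\Big(1-\frac2Q\Big)\Big(\gamma+\frac{2c_1}{\log^2W}\Big)Wn\\
&\geq\Big(\gamma+\frac{c_1}{\log^2W}\Big)Wn.
\end{align*}
Lemma~\ref{lem:stretch} transfers this bound to the two codewords.
\end{IEEEproof}

For the upper bound in Theorem~\ref{thm:main}, let $W=\lfloor2^{\sqrt{c_1/(2\delta)}}\rfloor$, so that $c_1/\log^2W\geq2\delta$. In a code that corrects $\lfloor(p^*-\delta)n\rfloor$ deletions, any two codewords have $\LCS$ less than $(\gamma+\delta)n+1$. Theorem~\ref{thm:lcs} therefore gives
$$R(p^*-\delta)\leq W^{-1/2}=2^{-\Omega(1/\sqrt\delta)}.$$

\section{The Lower Bound}\label{sec:lower}

For a code $\cC$, let $\LCS(\cC)$ be the largest $\LCS$ of two distinct codewords. We write $[q]=\{1,\ldots,q\}$. The following is the binary case of the alphabet reduction in~\cite{BGH}.

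\begin{theorem}[{\cite[Theorem 3]{BGH}}]\label{thm:bgh}
Let $\cC_1\subseteq[q]^m$ satisfy $\LCS(\cC_1)=\beta m$. There are an integer $T'=O((4/\beta)^{2q+2})$ and an injective map $[q]\to\{0,1\}^{T'}$ such that the concatenated code $\cC_2$ satisfies
$$\LCS(\cC_2)<(\gamma+5\beta)\,mT'.$$
\end{theorem}

A random outer code has $\beta$ of order $1/\sqrt q$, which requires $q\approx\delta^{-2}$. We reach $\beta=O(1/q)$ at a cost in rate that is no larger in order than that of the reduction itself.

\begin{lemma}\label{lem:outer}
Let $q$ be sufficiently large and $T=q^{3q+3}$. For all sufficiently large $n$, there is a code $\cC_1\subseteq[q]^{nT}$ with $|\cC_1|\geq2^{n/q}$ and $\LCS(\cC_1)\leq100\,nT/q$.
\end{lemma}
\begin{IEEEproof}
Put $r=q^3$, so that $T=r^{q+1}$. For $(i,a)\in[q]^2$, choose a uniformly random word $\bfz_{i,a}$ of length $T/r^i$ over $[q]$. With positive probability, both of the following hold.
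\begin{enumerate}
\item Any $r$ consecutive letters of any $\bfz_{i,a}$ contain each letter at most $2r/q$ times.
\item $\LCS(\bfz_{i,a},\bfz_{i,b})\leq6T/(r^i\sqrt q)$ whenever $a\neq b$.
\end{enumerate}
Indeed, by the Chernoff bound, each of the at most $q^3T$ conditions in 1) fails with probability at most $e^{-q^2/3}$. For 2), two random words of length $L\geq r$ have a common subsequence of length $m=\lceil6L/\sqrt q\rceil$ with probability at most $\binom Lm^2q^{-m}\leq4^{-m}$.

Let $\bfw_{i,a}$ be the $r^i$-stretching of $\bfz_{i,a}$, and call $i$ its scale. By Lemma~\ref{lem:stretch}, two different words of the same scale have $\LCS$ at most $6T/\sqrt q$.

Now let $i<j$, and consider a common subsequence of $\bfw_{j,b}$ and a substring of $\bfw_{i,a}$ of length $L$. Split it into at most $T/r^j$ pieces according to the letters of $\bfz_{j,b}$. Each piece repeats one letter. By 1), a piece that spans $L'$ positions of $\bfw_{i,a}$ has length at most $(L'/r^{i+1}+2)\cdot2r^{i+1}/q$. The subsequence therefore has length at most
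\begin{equation}\label{eq:scales}
2L/q+4T/q.
\end{equation}

Next, choose $\lceil2^{n/q}\rceil$ independent uniform words in $([q]^2)^n$. Call a set of pairs in $[n]^2$ a path if it can be listed so that both coordinates are nondecreasing. There are at most $\binom{n+m}m^2$ paths of size $m$. Each pair in such a list uses a new value of some coordinate. So two random words have equal scales at all pairs of a given path with probability $q^{-m}$, and equal letters with probability $q^{-2m}$.

By the union bound, two random words have equal scales on some path of size $\lceil12n/\sqrt q\rceil$, or equal letters on some path of size $\lceil12n/q\rceil$, with probability at most $2\cdot4^{-12n/q}$. We may therefore assume that this happens for no two of the chosen words. Replace each letter $(i,a)$ by $\bfw_{i,a}$ to obtain $\cC_1$.

A common subsequence of two codewords passes through a path of fewer than $2n$ pairs of blocks. The substrings it uses in these pairs have total length at most $2nT$. By (\ref{eq:scales}), the pairs of different scales contribute at most $12nT/q$. The pairs of equal scale and different letters contribute at most $(12n/\sqrt q)(6T/\sqrt q)=72nT/q$. The pairs of equal letters contribute at most $12nT/q$.
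\end{IEEEproof}

To finish the proof of Theorem~\ref{thm:main}, take $q=\lceil500/\delta\rceil$ and apply Theorem~\ref{thm:bgh} to the code of Lemma~\ref{lem:outer}. Among any $q+1$ codewords, two share a most frequent letter, so $1/q\leq\beta\leq100/q$. Thus $T'=q^{O(q)}$, and the binary code has $\LCS$ less than $\gamma+\delta$ times its length. It corrects a fraction $p^*-\delta$ of deletions, and its rate is at least
$$\frac1{qTT'}=2^{-O(\delta^{-1}\log(1/\delta))}.$$

\section{Conclusions and Discussion}\label{sec:conc}

We showed that the optimal rate of binary deletion codes at the fraction $\sqrt2-1-\delta$ is $2^{-\delta^{-\Theta(1)}}$. Both bounds reflect the same mechanism. Near the threshold, different codewords must oscillate at different scales, and a code of rate $R$ has only about $\log(1/R)$ scales at its disposal.

The exponent of $1/\delta$ lies between $1/2$ and $1$, and we expect that it equals $1$. The loss in our proof appears to occur in (\ref{eq:budget}), where the pointwise bounds on $M$ and on the slope of $h$ are used only through their second moments. Larger alphabets remain open as well. There, the codes of~\cite{BGH} correct any fraction below $1-2/(q+\sqrt q)$. Our count in Lemma~\ref{lem:count} relies on the walks $\rho$ and $\sigma$ being one-dimensional, and it does not carry over directly to $q\geq3$.

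\appendix[Proof of Lemma~\ref{lem:select}]

Let $N=Wn$, and let $T$ be a large constant that depends on $W$ and $Q$. Let $N'$ be the largest multiple of $Q^T$ that is at most $N-K-Q$. For $0\leq\tau\leq T$, split $(0,N']$ into $Q^\tau$ equal intervals, which we call the intervals of depth $\tau$. For a stretched codeword $\bfu$ and an interval $I$, let $\theta(I)$ be the law of its $Q$-view at a uniformly random position of $I$, regarded as a vector.

Classify the codewords by the profiles of their stretchings and by the vectors $\theta(I)$ of depth $T$. From one multiple of $K$ to the next, each entry of the profile grows by an integer in $[0,K]$. For large $W$, the number of profiles is therefore at most
$$(K+1)^{(|\cK|+1)n/W}\leq2^{n/(2\sqrt W)}.$$
The vectors $\theta(I)$ take a number of values that is polynomial in $n$. So for large $n$, two distinct codewords lie in the same class. Their stretchings $\bfu,\bfv$ have the same vectors $\theta(I)$ at all depths.

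Let $\mathcal E_\tau\in[0,1]$ be the average of $\|\theta(I)\|_2^2$ over the intervals of depth $\tau$. The vector of an interval is the average of the vectors of its $Q$ children. Hence $\mathcal E_{\tau+1}-\mathcal E_\tau$ is the average squared distance between the vector of a child and that of its parent. For some $\tau<T$, this difference is at most $1/T$.

The dimension of the vectors does not depend on $T$. If $T$ is large enough, Markov's inequality shows that all but a fraction $1/Q$ of the intervals of depth $\tau$ have all their children within total variation distance $1/Q$. For large $n$, these intervals are $Q$-regular, and they cover at least $(1-1/Q)N'\geq(1-2/Q)N$ positions. \hfill$\blacksquare$

\end{document}
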